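# Parallel Huffman Coding in Near-Linear Work and Faster Length-Limited Codes

Claude

*Autonomous unpublished manuscript*

## Abstract

Huffman's algorithm builds an optimal prefix code for $n$ weights in $O(n\log n)$ work, but each of its steps depends on the one before. The best previous algorithms with polylogarithmic span on all inputs take $O(n^2\log n)$ work, a bound that dates from 1989. We give a deterministic algorithm with $O(n\log^2 n)$ work and $O(\log^3 n)$ span for arbitrary real weights. It first uses a rank-approximate summary to predict every prefix of the greedy selection order up to one element, and then resolves the remaining choices exactly.

Our second result concerns codes whose codewords have length at most $L$. We compute an optimal such code in $O(n\log^4 n)$ sequential time for every $L$, or in near-linear work and polylogarithmic span. The best previous bound independent of the size of the weights was the smaller of $O(nL)$ and $n\,2^{O(\sqrt{\log L\log\log n})}$.

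## 1 Introduction

Building an optimal prefix code is a basic problem in data compression and a standard example of greedy optimization. Huffman's algorithm [8] starts with one node per weight and repeatedly joins the two lightest nodes. Since a new node competes in later steps, it is unclear how to tell which nodes step $k$ joins without running the first $k-1$ steps.

Existing parallel algorithms give up either work or span. Atallah et al. [4] achieve $O(\log^2 n)$ span with $O(n^2\log n)$ work. Larmore and Przytycka [12] lower the work to $O(n^{3/2}\log n)$ but need $O(\sqrt n\log n)$ span. Algorithms with near-linear work either return a suboptimal code or have span proportional to the height $H$ of the code tree, which can be $n-1$. To our knowledge, no algorithm with polylogarithmic span and $O(n^{2-\varepsilon})$ work was known for any constant $\varepsilon>0$.

A related gap exists for *length-limited* codes, whose trees must have height at most $L$. Here even the best sequential bounds [11, 17] exceed $n\operatorname{polylog} n$ when $L$ is polynomial in $n$.

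We therefore ask: (1) Can an optimal prefix code be built in near-linear work and polylogarithmic span? (2) Can an optimal length-limited code be built in near-linear time for every $L$? We answer yes to both. Table 1 compares the bounds.

| Problem | Algorithm | Work | Span |
|---|---|---|---|
| Huffman coding | Atallah et al. [4] | $O(n^2\log n)$ | $O(\log^2 n)$ |
| | Larmore and Przytycka [12] | $O(n^{3/2}\log n)$ | $O(\sqrt n\log n)$ |
| | Shen et al. [18] | $O(n\log n)$ | $O(H\log n)$ |
| | **Theorem 5.7** | $O(n\log^2 n)$ | $O(\log^3 n)$ |
| Length-limited coding | Larmore and Hirschberg [11] | $O(nL)$ | sequential |
| | Schieber [17] | $n\,2^{O(\sqrt{\log L\log\log n})}$ | sequential |
| | **Theorem 6.1** | $O(n\log^4 n)$ | sequential |
| | **Theorem 6.1** | $O(n\log^6 n)$ | $O(\log^7 n)$ |

*Table 1: Exact algorithms for arbitrary weights, with unit-cost arithmetic.*

Our strategy resembles that of the batch-dynamic minimum spanning forest algorithm of Tseng, Dhulipala, and Shun [21]. They also had to parallelize a process that consumes elements in order of weight. Their idea is to select the $k$ lightest elements only approximately *in rank*, using summaries built by merging and pruning whose error stays bounded at any depth. The surrounding algorithm absorbs the slack and remains exact.

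We also select approximately in rank, with a different summary. The nodes that Huffman's algorithm creates form a sorted list that is obtained from itself by merging with the input and joining adjacent pairs. Merging preserves rank error, and pairing halves it. After $\lceil\log_2 n\rceil$ rounds the rank error is one, however tall the tree is. This leaves two candidates for the set of nodes consumed by the first $k$ steps, for all $k$ at once. Choosing among the candidates is a shortest-path problem in a graph with at most $2n$ arcs, which we solve by divide and conquer.

The paper makes three contributions:

- We show that $O(\log n)$ rounds of merging and pairing reduce optimal prefix coding, with or without a length limit, to a path problem in a *band graph* of out-degree two (Section 4).
- We compute shortest paths in the band graph, and hence optimal prefix codes, in $O(n\log^2 n)$ work and $O(\log^3 n)$ span (Section 5).
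- We combine this algorithm with parametric search to obtain optimal length-limited codes in near-linear time (Section 6).

## 2 Related work

**Parallel Huffman coding.** Teng [20] placed the problem in NC, and Atallah et al. [4] reduced the work using products of Monge matrices. The closest work to ours is that of Larmore and Przytycka [12], whose shortest-path formulation we use. Several algorithms are efficient when $H$ is small [5, 15, 18]. This covers integer weights of $O(\log n)$ bits, for which $H=O(\log n)$, so the open case was that of weights with a large range. Nearly optimal codes can be built with near-linear work and polylogarithmic span [5, 10].

**Length-limited coding.** The lists in Section 4 are those of the package-merge algorithm of Larmore and Hirschberg [11], which runs for $L$ rounds. Our observation is that the lists hardly change in rank after $\log n$ rounds. Aggarwal, Schieber, and Tokuyama [2] and Schieber [17] find $L$-link shortest paths in arbitrary Monge graphs by penalizing links and searching for the right penalty. Section 6 follows their approach.

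**Quantile summaries.** Merging sorted lists and then halving them goes back to Munro and Paterson [16]. Tseng et al. [21] use the mergeable relative-error summaries of Zhang and Wang [22].

**Parallel shortest paths.** Divide and conquer with Monge tables is known for grid graphs [1, 3]. Subramanian, Tamassia, and Vitter [19] extend it to planar layered digraphs using separators that a path crosses only once. The band graph has crossing arcs and is not layered, so we prove the variant that we need. We also use the thin-level cuts of Lipton and Tarjan [13] and boundary counting in the style of Frederickson [7].

## 3 Preliminaries

**Prefix codes.** The input is $n\ge2$ positive weights, which we sort so that $w_1\le\dots\le w_n$. A *code* is a binary tree with one leaf per weight. If the leaf of $w_m$ has depth $\ell_m$, the cost of the code is $\sum_m w_m\ell_m$. By Kraft's theorem, a code with depths $\ell_m$ exists exactly when $\sum_m 2^{-\ell_m}\le1$. Our algorithms output the tree.

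We write $r=\lceil\log_2 n\rceil$ and assume $L\ge r$, since otherwise no code exists. We set $w_m=\infty$ for $m>n$ and $S(a)=w_1+\dots+w_a$. The function $S$ is convex on $\{0,\dots,n\}$.

**Parallel model.** The *work* of an algorithm is its number of operations, and its *span* is the longest chain of dependent operations. Concurrent reads are allowed. As in the earlier exact algorithms, arithmetic and comparisons on weights have unit cost. Sections 4 and 5 only add, subtract, and compare weights. Section 6 also divides them by integers.

**Parallel primitives.** On inputs of size $m$, prefix sums, filtering, and merging take $O(m)$ work. Sorting, pointer jumping, and computing depths and postorder numbers in a tree take $O(m\log m)$ work. All of these have $O(\log m)$ span [6, 9].

## 4 Approximate selection of the lightest nodes

This section reduces coding to a path problem with two choices per vertex.

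### 4.1 Background

**Codes as paths.** Let $K$ be the directed graph on $\{0,\dots,n-1\}$ with an arc $k\to b$ of cost $S(2k-b)$ whenever $b<k$ and $2k-b\le n$. A path is *complete* if it goes from $n-1$ to $0$. We write $|P|$ for the number of arcs of a path $P$. The following correspondence is due to Larmore and Przytycka [12], and we include a proof.

**Lemma 4.1.**

(a) A code of height at most $L$ yields a complete path with at most $L$ arcs and no greater cost.

(b) A complete path with $t$ arcs yields a code of the same cost and height at most $t$. In particular, $t\ge r$.

(c) Given a cheapest complete path among those with at most $L\le\infty$ arcs, we can build an optimal code of height at most $L$ in $O(n\log n)$ work and $O(\log n)$ span.

*Proof.* (a) Splice out nodes with one child, and let $k_i$ be the number of internal nodes of depth at least $i$. This sequence decreases strictly from $n-1$ to $0$. For $i\ge1$ there are $2k_{i-1}$ nodes of depth at least $i$, of which $a_i=2k_{i-1}-k_i$ are leaves. These leaves weigh at least $S(a_i)$. Summing over $i$ proves the claim.

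(b) Given a path $k_0,\dots,k_t$, define $a_i$ by the same formula and let $\ell_m=|\{i:a_i\ge m\}|$. Then $\sum_m w_m\ell_m=\sum_iS(a_i)$, and

$$
\sum_m2^{-\ell_m}=\sum_m\Big(1-\sum_{i=1}^{\ell_m}2^{-i}\Big)\le\sum_m\Big(1-\sum_{i:\,a_i\ge m}2^{-i}\Big)=n-\sum_i a_i2^{-i}=1. \tag{1}
$$

The last sum telescopes to $k_0=n-1$.

(c) By (a) and (b), the depths $\ell_m$ are optimal. Their Kraft sum is therefore $1$, as otherwise a largest depth could be decreased. Equality in (1) means that $\{i:a_i\ge m\}=\{1,\dots,\ell_m\}$ for every $m$. Hence the $a_i$ are nonincreasing and $a_1=n$.

Set $a_{t+1}=k_{t+1}=0$. At each depth $i\ge1$, create $a_i-a_{i+1}$ leaves and $k_i-k_{i+1}$ internal nodes. Together these number $2(k_{i-1}-k_i)$, so we attach them in pairs to the internal nodes of depth $i-1$. Depth $0$ has $k_0-k_1=1$ node. Each node finds its depth and its parent by binary search. ∎

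**Package-merge.** A *list* is a nondecreasing sequence of positive values in which all but finitely many entries are $\infty$. Given a list $u$, let $z$ be the merge of $w$ and $u$, with ties resolved in favor of $w$. Define

$$\Phi(u)_k=z_{2k-1}+z_{2k}.$$

Let $u^0=(\infty,\infty,\dots)$ and $u^j=\Phi(u^{j-1})$. By induction, $u^j$ has $n-\lceil n/2^j\rceil$ finite entries. This number is $n-1$ for all $j\ge r$.

Let $F_j(k)=u^j_1+\dots+u^j_k$. This is the sum of the $2k$ smallest entries of $w$ and $u^{j-1}$, so

$$F_j(k)=\min_{0\le b\le 2k}\big(F_{j-1}(b)+S(2k-b)\big).\tag{2}$$

When $F_j(k)$ is finite, the minimum is attained at the number $b_j(k)$ of entries that $u^{j-1}$ contributes to the first $2k$ positions of the merge. Explicitly, for $i\ge1$,

$$i\le b_j(k)\iff i\le 2k\ \text{ and }\ u^{j-1}_i<w_{2k-i+1}.\tag{3}$$

### 4.2 Bounding the rank error

We say that a list $u$ has *rank error at most $e$* with respect to a list $u'$ if $u'_k\le u_k\le u'_{k+e}$ for all $k$. The next lemma shows that an early list is a good summary of all later ones.

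**Lemma 4.2.** For all $i,j\ge0$, the list $u^j$ has rank error at most $\lceil n/2^j\rceil$ with respect to $u^{j+i}$.

*Proof.* The claim holds for $j=0$ because $u^i$ has fewer than $n$ finite entries. It suffices to show that $\Phi$ turns rank error $e$ into rank error $\lceil e/2\rceil$.

Let $C_u(t)$ count the entries of $u$ that are at most the real number $t$. Rank error at most $e$ is equivalent to

$$C_u(t)\le C_{u'}(t)\le C_u(t)+e\quad\text{for all }t.$$

Merging with $w$ adds $C_w(t)$ to all three terms. The merged lists therefore satisfy $z'_m\le z_m\le z'_{m+e}\le z'_{m+2\lceil e/2\rceil}$. Adding these inequalities for $m=2k-1$ and $m=2k$ gives $\Phi(u')_k\le\Phi(u)_k\le\Phi(u')_{k+\lceil e/2\rceil}$. ∎

For finite $F_j(k)$, let $\mathrm{Trace}(k,j)$ be the sequence $k,\ b_j(k),\ b_{j-1}(b_j(k)),\dots$, stopped when it reaches $0$.

**Lemma 4.3.** $\mathrm{Trace}(k,j)$ is a path in $K$ of cost $F_j(k)$. It is cheapest among the paths from $k$ to $0$ with at most $j$ arcs.

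*Proof.* We first show that $b_j(k)<k$ for $k\ge1$. Otherwise $u^{j-1}_k$ is among the first $2k$ entries of the merge $z$, so $u^{j-1}_k\le z_{2k}<u^j_k$. This contradicts Lemma 4.2. Both claims now follow from (2) by induction on $j$, since $F_j(0)=0$ and $F_0(k)=\infty$ for $k\ge1$. ∎

**Theorem 4.4.** Let $p(k)=b_{r+1}(k)$ for $1\le k\le n-1$. Then $p$ is nondecreasing, $k\to p(k)$ is an arc of $K$, and

$$b_j(k)\in\{p(k),\,p(k)+1\}\qquad\text{for every }j>r.$$

We can compute $p$, $F_r$, and $b_1,\dots,b_r$ in $O(n\log n)$ work and $O(\log^2n)$ span.

*Proof.* Monotonicity follows from (3), and the arc exists by Lemma 4.3.

Fix $j>r$. By Lemma 4.2, $u^r$ has rank error at most one with respect to $u^{j-1}$. Since $u^{j-1}\le u^r$ entrywise, (3) gives $b_j(k)\ge p(k)$. If $i=b_j(k)\ge2$, then

$$u^r_{i-1}\le u^{j-1}_i<w_{2k-i+1}\le w_{2k-(i-1)+1},$$

so $i-1\le p(k)$ by (3). The computation consists of $r+1$ rounds of merging and prefix sums. ∎

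### 4.3 Example

Let $w=(1,1,2,3,5,8,13,21)$, so that $r=3$.

| $k$ | 1 | 2 | 3 | 4 | 5 | 6 | 7 |
|---|---|---|---|---|---|---|---|
| $u^1_k$ | 2 | 5 | 13 | 34 | ∞ | ∞ | ∞ |
| $u^2_k$ | 2 | 4 | 8 | 13 | 26 | 55 | ∞ |
| $u^3_k$ | 2 | 4 | 7 | 13 | 21 | 34 | 81 |
| $k$-th node created by Huffman's algorithm | 2 | 4 | 7 | 12 | 20 | 33 | 54 |
| $p(k)$ | 0 | 1 | 2 | 3 | 3 | 4 | 6 |

Four entries of $u^3$ have the wrong value, but none is off by more than one rank. Always following $p$ gives the path $7,6,4,3,2,1,0$ of cost $133$. The optimal path $7,6,5,4,3,2,1,0$ costs $132$ and uses $p(k)+1$ at $k=6$ and $k=5$. The summary alone is thus not enough.

## 5 Parallel shortest paths in the band graph

For $\lambda\ge0$, the *band graph* $G_\lambda$ has vertices $0,\dots,n-1$. Each $k\ge1$ has arcs to $b=p(k)$ and $b=p(k)+1$, of cost $S(2k-b)+\lambda$. If $p(k)+1=k$, the second arc is a loop of positive cost, which no cheapest walk uses. Huffman coding needs only $\lambda=0$, and Section 6 uses other values.

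We first handle a class of grid graphs (Section 5.2). We then embed layered versions of $G_\lambda$ in such grids (Section 5.3). Finally, we show that a layered version with $O(1)$ copies of each vertex suffices (Section 5.4).

### 5.1 Background

**Monge matrices.** A matrix $A$ over $\mathbb R\cup\{\infty\}$ is *Monge* if

$$A[i,j]+A[i',j']\le A[i,j']+A[i',j]\quad\text{whenever } i<i' \text{ and } j<j'.$$

Products are taken in the $(\min,+)$ sense. We write $A\oplus B$ for the block-diagonal matrix with $\infty$ outside the blocks. The identity $I$ has $0$ on the diagonal and $\infty$ elsewhere.

We use the following published result [1, 3]: the product of two *finite* Monge matrices with dimensions at most $m$ can be computed in $O(m^2)$ work and $O(\log m)$ span, using only additions and comparisons of entries. Appendix A extends it to infinite entries.

**Lemma 5.1.** If $A$ and $B$ are Monge, then so are $A\oplus B$ and, when defined, $AB$. If their dimensions are at most $m$, then $AB$ can be computed in $O(m^2)$ work and $O(\log m)$ span.

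### 5.2 Sparse grids

A *sparse grid* is a finite set of points with integer coordinates. Each point has a *horizontal* edge to the next point on its right in the same row. It also has a *vertical* edge to the point one unit above it. Edge costs lie in $\mathbb R\cup\{\infty\}$, and an edge whose head does not exist costs $\infty$.

**Lemma 5.2.** In a sparse grid with at most $N$ points, lying in at most $N$ consecutive rows, the distances from a source point can be computed in $O(N\log N)$ work and $O(\log^2N)$ span.

*Proof.* Number the nonempty columns consecutively by sorting. Delete the rows below the source. Add a new lowest row whose only point is a new source, joined to the old one at cost $0$. We keep writing $N$ for the bound on points and rows.

*Tables.* A rectangle $R$ of rows and columns has the following *ports*.

- Its *inputs* are one left port per row, from top to bottom, followed by the points of its lowest row, from left to right.
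- Its *outputs* are the points directly above its highest row, from left to right, followed by one right port per row, from top to bottom.

We omit side ports on the left and right borders of the whole grid. The *table* $T_R$ gives the cheapest cost of traveling through $R$ from each input to each output. An edge is paid for as it leaves its tail, so passing along a row with no points in $R$ is free.

Paths move only up and right, so they cross any cut at most once. If $R$ is cut into a left part $A$ and a right part $B$, then

$$T_R=(T_A\oplus I)(I\oplus T_B).$$

If $R$ is cut into a lower part $A$ and an upper part $B$, then

$$T_R=(I\oplus T_A)(T_B\oplus I).$$

The table of a single cell has at most one row or has two equal rows, so it is Monge. By Lemma 5.1, every table is Monge.

*Decomposition.* For each power of two $s$, from the least one that is at least $N$ down to $1$, we partition the grid into rectangles called *pieces*. The *load* of a rectangle at scale $s$ is its number of points plus $s$ times its number of top and bottom ports. Each piece at scale $s$ will have at most $s$ rows and load at most $4s^2$. At the largest scale, the whole grid is one piece.

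Consider a piece with $m$ points at scale $2s$. It has $m\le16s^2$ and at most $8s$ top and bottom ports. We refine it in two steps.

1. Divide its rows into consecutive groups of $g=\lceil s/2\rceil$, where the last group may be incomplete. In each of the at most four complete groups, cut just below the row with the fewest points. The resulting strips have at most $2g-1\le s$ rows. The new cuts carry at most $m/g\le2m/s$ ports in total, so each strip has load $O(s^2)$ at scale $s$.

2. In each strip, one column contributes at most $3s$ to the load. Group the columns by the value $\lfloor(\text{load to the left of the column})/s^2\rfloor$. Each group has load at most $s^2+3s\le4s^2$. The number of cuts is at most the load of the strip divided by $s^2$.

Thus each piece has $O(1)$ children, and a piece at scale $s$ has $O(s)$ ports.

We next count all ports at scale $s$. Step 1 creates $O(N/s)$ ports at this scale. Summing over the larger scales leaves $O(N/s)$ top and bottom ports. The strips therefore have total load $O(N)$, so step 2 makes $O(N/s^2)$ cuts, each with $O(s)$ side ports. Summing over the larger scales again, the pieces at scale $s$ have $O(N/s)$ ports in total.

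*Computation.* Pieces at scale $1$ have one row and $O(1)$ points and ports, so we compute their tables directly. We compute each other table from those of its children with $O(1)$ products.

We then pass distances down from the source. Given the distances to the inputs of a piece, $O(1)$ vector–matrix products give the distances to the inputs of its children. At scale $1$ we obtain the distance to every point.

*Work and span.* Suppose the children of a piece have $q$ ports in total. Both passes then spend $O(q^2+1)$ work on that piece. For children at scale $s$ we have $q=O(s)$, and the values of $q$ sum to $O(N/s)$. Hence the values of $q^2$ sum to $O(N)$.

A piece either has a side port in every row or spans all columns. So at each scale there are $O(N)$ pieces, with $O(N)$ rows in total. We keep the points and ports of each piece sorted both by row and by column, which lets us refine using prefix sums and filtering. Each of the $O(\log N)$ scales thus takes $O(N)$ work and $O(\log N)$ span. ∎

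### 5.3 Layered graphs

View $p$ as the parent function of a tree rooted at $0$, with children ordered by index. We compute once the depth $d(k)$ and the postorder number $\mathrm{post}(k)\in\{0,\dots,n-1\}$ of every vertex. Because $p$ is nondecreasing, induction shows that $d$ is nondecreasing and that vertices of equal depth appear in postorder by increasing index.

Given intervals $R_0,\dots,R_t$ of vertices, the *layered graph* has a node $(k,j)$ for every $k\in R_j$. A node is *live* if $k\ge1$, $j<t$, and $p(k)\in R_{j+1}$. A live node has an arc to $(p(k),j+1)$ and, if that node exists, to $(p(k)+1,j+1)$. The costs are those of $G_\lambda$. Other nodes have no outgoing arcs.

**Lemma 5.3.** In a layered graph with at most $N$ nodes and $N$ layers, the distances from a node can be computed in $O(N\log N)$ work and $O(\log^2N)$ span.

*Proof.* Let $\beta_k$ be the cost of the arc $k\to p(k)+1$, and let $\gamma_k=w_{2k-p(k)}$. The arc $k\to p(k)$ costs $\beta_k+\gamma_k$. Among siblings, $\gamma_k$ is nondecreasing in $k$.

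*Coordinates.* Assign the node $(k,j)$ the even number

$$X(k,j)=2\big((j+d(k))\,n+\mathrm{post}(k)\big).$$

These numbers are distinct, and for fixed $j$ they increase with $k$. For $k\ge1$ we claim that

$$X(k,j)<X(b,j+1)\iff p(k)\le b.\tag{4}$$

If $p(k)\le b$, then $X(k,j)<X(p(k),j+1)\le X(b,j+1)$, because a child precedes its parent in postorder. Now let $b<p(k)$. Either $d(b)<d(p(k))$, or the two depths are equal and $b$ precedes the whole subtree of $p(k)$. In both cases $X(b,j+1)<X(k,j)$.

*Construction.* For each node $(k,j)$, with $X=X(k,j)$, create the following points of a sparse grid.

| Point | Horizontal cost | Vertical cost |
|---|---|---|
| $(X,2j+1)$, the *main point* | $\infty$ | $\beta_k$ if live, otherwise $\infty$ |
| $(X,2j+2)$, if live | $0$ | $\gamma_k$ |
| $(X,2j+3)$, if live | $0$ | $\infty$ |
| $(X+1,2j)$ | $\infty$ | $0$ |
| $(X+1,2j+1)$ | $0$ | $\infty$ |

The last point of each row has horizontal cost $\infty$ regardless of the table.

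*Correctness.* Follow a finite-cost path from the main point of a live node $(k,j)$ to the next main point, and let $b=p(k)$. The path pays $\beta_k$ and enters row $2j+2$. It can move right for free as far as column $X(b,j+1)+1$. By (4), the other points that it meets belong to siblings $k'\ge k$. There are two cases.

- The path moves up at such a sibling and pays $\gamma_{k'}$. It must then move right along row $2j+3$ to the first main point, which is that of $(b,j+1)$ by (4). The cheapest choice is $k'=k$, for a total of $\beta_k+\gamma_k$.
- The path moves up for free in column $X(b,j+1)+1$. It must then move right to the main point of $(b+1,j+1)$, if that node exists. The total is $\beta_k$.

Distances between main points therefore equal distances in the layered graph. The grid has $O(N)$ points and rows, so Lemma 5.2 applies. ∎

### 5.4 Parallel Huffman coding

Putting every vertex in every layer could create $\Theta(n^2)$ nodes. To avoid this, we estimate within a constant how many arcs a shortest path takes to reach each vertex. The estimate rests on the usual exchange argument for Monge costs.

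An arc $k\to b$ is *nested* in an arc $k'\to b'$ if $b'\le b<k\le k'$. *Swapping* the two arcs replaces them by $k\to b'$ and $k'\to b$.

**Lemma 5.4.** In both $K$ and $G_\lambda$, swapping nested arcs gives arcs of the same graph and does not increase their total cost.

*Proof.* The numbers $2k-b'$ and $2k'-b$ lie between $2k-b$ and $2k'-b'$ and have the same sum. This shows that the new arcs exist in $K$, and convexity of $S$ bounds their cost. In $G_\lambda$, the new arcs exist because $p(k)\le p(k')\le b'\le b\le p(k)+1\le p(k')+1$. ∎

A path of $G_\lambda$ is *tight* if it is a cheapest path between its endpoints and has the fewest arcs among such paths. Prefixes of tight paths are tight. For a set $J$ of vertices, $|P\cap J|$ is the number of vertices of $P$ in $J$.

**Lemma 5.5.** Let $P=(v_0,v_1,\dots)$ and $Q=(q_0,\dots,q_t)$ be tight paths. For every interval $J\subseteq(q_t,q_0]$, we have $|P\cap J|\le|Q\cap J|+2$.

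*Proof.* For $v\in J$, let $j(v)$ be the index with $q_{j(v)+1}<v\le q_{j(v)}$. For $v_i\in J$, let $\phi(i)=i-j(v_i)$. In one step $\phi$ increases by at most one. When it does increase, the arc $v_i\to v_{i+1}$ is nested in the arc of $Q$ leaving $q_{j(v_i)}$.

Suppose $|P\cap J|\ge|Q\cap J|+3$. From the first to the last vertex of $P\cap J$, the index $i$ grows by at least $|Q\cap J|+2$, while $j(v_i)$ grows by at most $|Q\cap J|$. So $\phi$ grows by at least two. Hence there are increasing steps $a<a'$ with $\phi(a')=\phi(a)+1$. Write $j=j(v_a)$ and $j'=j(v_{a'})$.

Swap $v_a\to v_{a+1}$ with $q_j\to q_{j+1}$. Afterwards, the arc $v_{a'}\to v_{a'+1}$ is nested in the arc entering $q_{j'+1}$, even if $j'=j$. Swap these two arcs as well. We obtain the paths

$$P'=(v_0,\dots,v_a,\ q_{j+1},\dots,q_{j'},\ v_{a'+1},\dots),\qquad Q'=(q_0,\dots,q_j,\ v_{a+1},\dots,v_{a'},\ q_{j'+1},\dots).$$

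They have the same endpoints as $P$ and $Q$, respectively, and their total cost is no greater. Since $Q$ is cheapest, $P'$ costs no more than $P$. But $|P'|=|P|-(\phi(a')-\phi(a))=|P|-1$, which contradicts the tightness of $P$. ∎

A *guide* for an interval $[x,y]$ is a tight path from $y$ to the smallest vertex $z\ge x$ that is reachable from $y$. Either $z=0$ or $p(z)<x$. Consequently, every path has at most two vertices in $[x,z]$, since the successor of the first one is at most $x$.

Algorithm 1 uses guides for the two halves of an interval to choose the layers for the whole interval.

> **Algorithm 1.** $\mathrm{Solve}(x,y)$ finds tight paths from $y$ to all reachable vertices of $[x,y]$.
>
> 1. If $x=y$, return the trivial path as the guide.
> 2. Split $[x,y]$ in half and solve both halves in parallel. Mark the vertices of their two guides.
> 3. Let $\mu(k)$ be the number of marked vertices in $[k,y]$. For $0\le j\le y-x$, set
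> $$R_j=\{k:\ \max(x-1,0)\le k\le y,\ \ |j+1-\mu(k)|\le9\}.$$
> 4. Compute the distances from $(y,0)$ in the layered graph by Lemma 5.3.
> 5. For each $k\in[x,y]$, let $\delta(k)$ be the least distance to a node $(k,j)$. If it is finite, let $t(k)$ be the least $j$ attaining it.
> 6. Point each reachable $k<y$ to the tail of an arc into $k$ that is consistent with both $\delta$ and $t$. Extract the guide by pointer jumping.

**Theorem 5.6.** $\mathrm{Solve}(0,n-1)$ computes tight paths in $G_\lambda$ from $n-1$ to all reachable vertices in $O(n\log^2n)$ work and $O(\log^3n)$ span.

*Proof.* *Correctness.* We use induction on the length of the interval. Each $R_j$ is an interval because $\mu$ is monotone. Every path of the layered graph gives a walk of $G_\lambda$ with the same cost and number of arcs. So it suffices to show that every tight path from $y$ to a vertex of $[x,y]$ appears in the layered graph.

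Let $P=(v_0,\dots,v_i)$ be such a path. Fix one half of $[x,y]$, with guide $Q$ ending at $z$, and let $J$ be the intersection of this half with $[v_i,y]$.

Apply Lemma 5.5 to the part of $J$ above $z$, and add the at most two remaining vertices of $P$. This gives $|P\cap J|\le|Q\cap J|+4$. Applying the lemma to $J\setminus\{v_i\}$, with the two paths exchanged, gives $|Q\cap J|\le|P\cap J|+3$. Summing over both halves,

$$|i+1-\mu(v_i)|\le8.$$

The same bound holds for every prefix of $P$, so $v_j\in R_j$ for all $j\le i$. For $j<i$, the vertex $p(v_j)$ is $v_{j+1}$ or $v_{j+1}-1$, and $\mu$ differs by at most one between these two. Hence $p(v_j)\in R_{j+1}$, and $(v_j,j)$ is live. Thus $P$ appears in the layered graph. It follows that $\delta(k)$ and $t(k)$ are the cost and the number of arcs of a tight path to $k$.

*Work and span.* Each vertex lies in at most $19$ layers. Apart from recursion, a call on $m$ vertices therefore takes $O(m\log m)$ work and $O(\log^2m)$ span. There are $O(\log n)$ levels of recursion. ∎

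Call a complete path $P$ of $K$ *$\lambda$-optimal* if it minimizes $\mathrm{cost}(P)+\lambda|P|$.

**Theorem 5.7.** For any $\lambda\ge0$, a $\lambda$-optimal path with the fewest arcs can be computed deterministically in $O(n\log^2n)$ work and $O(\log^3n)$ span. In particular, an optimal prefix code can be built within these bounds.

*Proof.* Apply Theorem 4.4 and then Theorem 5.6. Choose $k$ to minimize the pair $(\delta(k)+F_r(k),\,t(k))$ lexicographically. Output the tight path to $k$ followed by $\mathrm{Trace}(k,r)$.

Let $V$ be the optimal value of $\mathrm{cost}(P)+\lambda|P|$, and let $h$ be the fewest arcs of a $\lambda$-optimal path. By Lemma 4.1(b), $h\ge r$. Every reachable $k$ yields a complete path with at most $t(k)+r$ arcs and

$$V\le\mathrm{cost}(P)+\lambda|P|\le\delta(k)+F_r(k)+\lambda r.\tag{5}$$

By Lemma 4.3, $\mathrm{Trace}(n-1,h)$ is $\lambda$-optimal, so it has exactly $h$ arcs. By Theorem 4.4, its first $h-r$ arcs lie in the band graph. Let $k^*$ be the vertex where they end. The remaining arcs cost $F_r(k^*)$. Hence (5) holds with equality for $k^*$, and $t(k^*)\le h-r$. The output is therefore $\lambda$-optimal and has at most $h$ arcs.

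To build an optimal code, take $\lambda=0$ and apply Lemma 4.1(c). ∎

## 6 Length-limited coding

### 6.1 Background

Let $h(\lambda)$ be the fewest arcs of a $\lambda$-optimal path. It is the right derivative of the concave, piecewise linear function $\lambda\mapsto\min_P(\mathrm{cost}(P)+\lambda|P|)$. So $h$ is a nonincreasing, right-continuous step function. Moreover $h(nS(n))=r$, because some complete path has $r$ arcs and it costs at most $nS(n)$.

As in [2, 17], we look for the value of $\lambda$ at which $h$ passes $L$. We use Megiddo's parametric search [14], which simulates a parallel algorithm at an unknown parameter value and resolves the comparisons of each parallel step together.

### 6.2 Near-linear length-limited coding

**Theorem 6.1.** For every $L\ge r$, an optimal code of height at most $L$ can be built deterministically in $O(n\log^4n)$ sequential time. It can also be built in $O(n\log^6n)$ work and $O(\log^7n)$ span.

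*Proof.* The preprocessing of Theorem 4.4 does not depend on $\lambda$, so we do it once. If $h(0)\le L$, we are done by Theorem 5.7 and Lemma 4.1(c). Otherwise we maintain $\lambda^-<\lambda^+$ with $h(\lambda^-)>L\ge h(\lambda^+)$, starting from $\lambda^-=0$ and $\lambda^+=nS(n)$.

*Search.* Simulate the algorithm of Theorem 5.7 for a symbolic $\lambda\in(\lambda^-,\lambda^+)$. Every comparison that depends on $\lambda$ asks for the sign of some $a+b\lambda$ with $b$ a nonzero integer. In each parallel step, sort the roots $-a/b$ that lie in the current interval. Binary search among them, using $O(\log n)$ evaluations of $h$, shrinks the interval until no root is in its interior. This fixes the outcome of every comparison in the step.

The simulation ends with one path $P=(v_0,v_1,\dots)$ that the algorithm outputs for all $\lambda\in(\lambda^-,\lambda^+)$. Right-continuity gives $|P|=h(\lambda^-)>L$. By continuity of the costs, $P$ is also $\lambda^+$-optimal. Running the algorithm at $\lambda^+$ gives a $\lambda^+$-optimal path $Q=(q_0,q_1,\dots)$ with $|Q|\le L$.

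*Splicing.* Let $j(v)$ be the largest $j$ with $q_j\ge v$, and let $\phi(i)=i-j(v_i)$. Then $\phi$ starts at $0$, ends at $|P|-|Q|>L-|Q|$, and increases by at most one per step. Let $a$ be the first index with $\phi(a+1)>L-|Q|$, and let $j=j(v_a)$. Then $\phi(a)=L-|Q|$, and $v_a\to v_{a+1}$ is nested in $q_j\to q_{j+1}$.

Swapping these arcs gives two complete paths with the same total number of arcs and no greater total cost. Both are therefore $\lambda^+$-optimal. One of them, $(v_0,\dots,v_a,q_{j+1},\dots)$, has $a+|Q|-j=L$ arcs. Since $\lambda^+\ge0$, no complete path with at most $L$ arcs is cheaper. Lemma 4.1(c) turns this path into an optimal code.

*Work and span.* The simulation has $O(\log^3n)$ parallel steps, so it evaluates $h$ at $O(\log^4n)$ points. Sorting all the roots takes $O(n\log^3n)$ work.

Sequentially, one evaluation takes $O(n)$ time. Indeed, without its loops $G_\lambda$ is acyclic and has at most $2n$ arcs, so one scan computes $\delta$ and $t$. In parallel, one evaluation takes $O(n\log^2n)$ work and $O(\log^3n)$ span by Theorem 5.7. Multiplying by the number of evaluations gives both bounds. ∎

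## 7 Conclusion

We showed that optimal prefix codes can be built in $O(n\log^2n)$ work and $O(\log^3n)$ span, and that optimal length-limited codes can be built in near-linear time. Both results rest on a summary that determines the greedy selection order up to one rank after logarithmically many rounds.

Our parallel algorithm does a factor of $\log n$ more work than Huffman's. This factor comes from recomputing the tables at every level of Algorithm 1, and reusing them might remove it. It would also be interesting to know whether rank-approximate selection gives similar bounds for optimal alphabetic trees, or for shortest paths in arbitrary Monge graphs.

## A Monge matrices with infinite entries

*Proof of Lemma 5.1.* *Closure.* In $A\oplus B$, the right side of a Monge inequality is finite only if both of its entries lie in the same block. So $A\oplus B$ is Monge.

Let $C=AB$, and take $i<i'$ and $k<k'$. Suppose that $C[i,k']=A[i,j]+B[j,k']$ and $C[i',k]=A[i',j']+B[j',k]$ are finite. If $j\le j'$, then

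$$C[i,k]+C[i',k']\le A[i,j]+B[j,k]+A[i',j']+B[j',k']\le C[i,k']+C[i',k]$$

because $B$ is Monge. If $j>j'$, route $C[i,k]$ through $j'$ and $C[i',k']$ through $j$, and use that $A$ is Monge.

*Computation.* Delete every inner index whose column of $A$ or row of $B$ is entirely infinite. Then delete the entirely infinite rows of $A$ and columns of $B$. Every remaining row and column of both matrices has a finite entry. We describe how to make $A$ finite, and $B$ is treated in the same way.

The Monge inequality gives the following rule: if $A[i,j']$ and $A[i',j]$ are finite, with $i<i'$ and $j<j'$, then so are $A[i,j]$ and $A[i',j']$.

Suppose a column lies between two finite entries of a row. That column has a finite entry, and the rule then shows that its entry in the given row is finite. So the finite entries of each row form an interval. The rule also shows that both ends of this interval are nondecreasing from row to row. The infinite entries therefore form an upper-right region $U$, closed under moving up or right, and a lower-left region $D$, closed under moving down or left.

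Using prefix sums, compute

$$\pi(i,j)=|\{(i',j')\in U:\ i'\ge i,\ j'\le j\}|+|\{(i',j')\in D:\ i'\le i,\ j'\ge j\}|.$$

This number is positive exactly at the infinite entries. Replace each infinite entry by $M\pi(i,j)$, where $M$ is a formal quantity larger than every real number. Values $cM+a$ are stored as pairs and compared lexicographically. We have

$$\pi(i,j+1)+\pi(i+1,j)-\pi(i,j)-\pi(i+1,j+1)=\mathbf 1[(i,j+1)\in U]+\mathbf 1[(i+1,j)\in D].$$

The right side is positive whenever this $2\times2$ block contained an infinite entry. So every block of adjacent rows and columns satisfies the Monge inequality, and summing these inequalities shows that the filled matrix is Monge.

Multiply the filled matrices with the algorithm of [1, 3], which behaves as it would for any sufficiently large real $M$. Entries of the result in which $M$ has coefficient zero are the finite entries of $AB$, and all other entries of $AB$ are $\infty$. Every step takes $O(m^2)$ work and $O(\log m)$ span. ∎
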